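\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\jb}[1]{\langle #1\rangle}
\def\inn#1#2{\langle#1,#2\rangle}

\begin{document}

\title[Endpoint estimates for oscillatory integral operators]{Endpoint $L^p$ estimates for oscillatory integral operators of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

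\begin{abstract}
In all odd dimensions, H\"ormander-type operators of any given signature are shown to be bounded at the critical Lebesgue exponent, uniformly in the frequency parameter $\lambda$. This removes the $\lambda^{\eps}$ loss from the theorems of Guth--Hickman--Iliopoulou and Hickman--Iliopoulou. In every even dimension, and for every signature, the corresponding estimate is shown to fail by a power of $\log\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The subject of this article is the behaviour of variable coefficient extension operators at the critical exponent. Let $n\geq2$, let $a\in C_c^\infty(\R^n\times\R^{n-1})$ be supported in the product of unit balls $B^n\times B^{n-1}$, and let $\phi$ be a smooth real function on this product such that:
\begin{itemize}
\item[H1)] $\partial^2_{\omega z}\phi(z;\omega)$ has rank $n-1$ everywhere.
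\item[H2)] If $G(z;\omega)$ is a unit vector orthogonal to all the $\partial_{\omega_j}\partial_z\phi(z;\omega)$, then the matrix $\partial^2_{\omega\omega}\inn{\partial_z\phi(z;\omega)}{G(z;\omega_0)}|_{\omega=\omega_0}$ is invertible for $(z;\omega_0)\in\supp a$.
\end{itemize}
The \emph{signature} $\sigma$ is the modulus of the difference between the numbers of positive and negative eigenvalues of this matrix, and is taken to be constant. For $\lambda\geq1$, the associated \emph{H\"ormander-type operator} \cite{Hor} is
\[
T^\lambda f(z):=\int_{B^{n-1}}e^{2\pi i\lambda\phi(z/\lambda;\omega)}a(z/\lambda;\omega)f(\omega)\,\ud\omega .
\]
Hickman and Iliopoulou \cite{HI} proved that, for all $\eps>0$,
\begin{equation}\label{HI}
\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\eps,\phi,a}\lambda^\eps\|f\|_{L^p(B^{n-1})}
\end{equation}
provided
\[
p\geq p(n,\sigma):=\begin{cases}
2\cdot\dfrac{\sigma+2(n+1)}{\sigma+2(n-1)}&\text{if $n$ is odd,}\\[8pt]
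2\cdot\dfrac{\sigma+2n+3}{\sigma+2n-1}&\text{if $n$ is even,}
\end{cases}
\]
and that this range cannot be enlarged. For $p>p(n,\sigma)$ the factor $\lambda^\eps$ can be dispensed with by the $\eps$-removal method of \cite{Tao} and \cite[\S12]{GHI}, but that method gives up the endpoint. The main result here is the endpoint estimate in odd dimensions.

\begin{theorem}\label{main}
Let $n\geq3$, let $T^\lambda$ be a H\"ormander-type operator of signature $\sigma$, and set
\[
p_*:=2\cdot\frac{\sigma+2(n+1)}{\sigma+2(n-1)},\qquad q_*:=2\cdot\frac{\sigma+2(n+1)}{\sigma+2n}<p_*.
\]
For every $q>q_*$ the estimate
\[
\|T^\lambda f\|_{L^{p_*}(\R^n)}\lesssim_{q,\phi,a}\|f\|_{L^q(B^{n-1})}
\]
holds uniformly in $\lambda\geq1$. In particular, if $n$ is odd, then \eqref{HI} holds with $\eps=0$ in the whole closed range $p\geq p(n,\sigma)$.
\end{theorem}

For odd $n$, the earlier results at $p=p_*$ are as follows.\medskip

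\noindent\underline{Minimal $\sigma$.} For $\sigma=0$ the uniform estimate, even with $q=2$, is Stein's theorem \cite{Stein}.\medskip

\noindent\underline{Maximal $\sigma$.} For $\sigma=n-1$, the bound \eqref{HI} is due to Lee \cite{Lee} when $n=3$ and to Guth--Hickman--Iliopoulou \cite{GHI} in general. Gao--Wu--Xi \cite{GWX} lowered the exponent on the right to $q_*$, retaining the $\lambda^\eps$ loss.\medskip

\noindent\underline{General $\sigma$.} The closest result is that of Ballesta-Yag\"ue--Hickman--Roy \cite{BHR}, who proved the $L^{q_*}\to L^{p_*}$ estimate for all signatures, again with a $\lambda^\eps$ loss. They also go below $p_*$ for certain phases satisfying a non-compression hypothesis.\medskip

Theorem~\ref{main} appears to be new for every odd $n$ and every $\sigma>0$. The first such case is the uniform $L^{10/3}$ estimate for positive-definite phases in $\R^3$.

\subsection{Sharpness}
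In even dimensions some loss is unavoidable.

\begin{proposition}\label{nec}
Let $n\geq2$ be even, let $1\leq\sigma\leq n-1$ be odd and let $p=p(n,\sigma)$. There is a H\"ormander-type operator of signature $\sigma$ such that, for all large $\lambda$,
\[
\|T^\lambda\|_{L^\infty(B^{n-1})\to L^p(\R^n)}\gtrsim(\log\lambda)^{1/2-1/p}.
\]
\end{proposition}

Thus \eqref{HI} holds with $\eps=0$ at $p=p(n,\sigma)$, for all operators of signature $\sigma$, if and only if $n$ is odd. For odd $n$ and $\sigma>0$ the condition $q\geq q_*$ is necessary in Theorem~\ref{main}, by \cite{BHR}. The case $q=q_*$, and the exact rate of growth in even dimensions $n\geq4$, are not settled here.

\subsection{Methodology: decoupling on small sets}
The outer layer of the proof combines refined decoupling \cite{GIOW,ILX} with a two-ends argument. This scheme is due to Wang--Wu \cite{WW}, and was applied to H\"ormander-type operators in \cite{GWX,BHR}. At spatial scale $R$, decoupling costs $R^\eps$. The new ingredient is that this cost disappears on sets close to the smallest possible size of a Kakeya set of curves.

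Throughout the article
\[
d:=n-1,\quad k:=\frac{d+\sigma}{2},\quad h:=\frac{d-\sigma}2,\quad
\gamma_0:=\frac2k,\quad \gamma_*:=\frac{4}{2d+\sigma},
\]
so that $\gamma_*<\gamma_0$ and $p_*=2+2\gamma_*$. Unless stated otherwise, $R\leq\lambda$ is a large power of $4$ and $\delta:=R^{-1/2}$. A function $f$ is \emph{admissible} at scale $R$ if it is supported in $B(0,4)\subset\R^d$ and $\int_{B(\omega,\delta)}|f|^2\leq\delta^d$ for all $\omega$. For $\Lambda\geq1$, a set is \emph{$\Lambda$-small} if it is a union of at most $\Lambda\delta^{-d/2-1}$ lattice $R^{1/2}$-cubes, all lying in one lattice $R$-cube.

The next statement involves the reduced phases and local energies of \S\ref{prelim}. Roughly, $Ef$ is the average of $|T^\lambda f|^2$ over an $R^{1/2}$-ball, and $E_b^Nf$ is its average over a plate with $k$ sides of length $1/b$ and $h$ sides of length $R^{1/2}$. The index $N$ records the decay of the weight.

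\begin{theorem}\label{key}
Let $n\geq3$. For all $\eps>0$ there exist $N$ and $C_\eps$ with the following property. If the phase is reduced, $f$ is admissible, $Y$ is $\Lambda$-small, $K>0$ and $b\in[\delta,1]$ is dyadic, then
\begin{equation}\label{key eq}
\int_{Y\cap\{E_b^{2N}f>K\,Ef\}}E^{2N}_bf\leq C_\eps\Lambda^\eps K^{-\gamma_0}R\|f\|_2^2+\Lambda^{-1}R.
\end{equation}
\end{theorem}

With $R^\eps$ in place of $\Lambda^\eps$, this is a form of refined decoupling. To prove it, decoupling is used only for $b$ within a factor $\Lambda^{O(1)}$ of $\delta$ or of $1$. Over all the remaining scales the energies are shown not to increase on $Y$, up to a bounded factor and a small error. The comparison of energies at consecutive scales is inspired by the high/low method of \cite{GMW}. Lossless estimates for the parabola have recently been obtained in \cite{DFGGL,Du}; they are not used here.

\subsection{The r\^ole of the signature}
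The energy can change at scale $1/b$ only through interference between waves whose frequencies differ by some $b\ba$ with $|\ba|\sim1$. The interference patterns carried by different directions cancel, unless many of these directions lie near a hyperplane whose spatial normal is close to $\ba$. Because of the averaging in $h$ directions, only vectors $\ba$ in the positive subspace of the Hessian occur. For these, the interfering waves separate \emph{transversally} to the hyperplane. Proposition~\ref{cross} shows that a small set has no room for such separation. This is in the spirit of transverse equidistribution \cite{Guth,GHI,HI}, although no algebraic variety is involved.

\subsection{Structure of the article}
\begin{itemize}
\item In \S\ref{nec sec} Proposition~\ref{nec} is proved.
\item In \S\ref{prelim} the phase is normalised and the local energies are introduced.
\item In \S\ref{dec sec} and \S\ref{geom sec} the decoupling and incidence estimates are established.
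\item In \S\ref{key sec} these are combined to prove Theorem~\ref{key}.
\item In \S\ref{lin sec} Theorem~\ref{main} is deduced.
\end{itemize}
The only deep results used without proof are the Bourgain--Demeter theorem for the elliptic paraboloid and Wolff's Kakeya maximal estimate. Implicit constants never depend on $\lambda$, $R$, $\Lambda$, $K$, $b$ or $f$. As usual, $\jb{y}:=(1+|y|^2)^{1/2}$, and $\fint$ denotes an average.

\section{Necessary conditions: even dimensions}\label{nec sec}

\subsection{Overview}
As in \cite[\S2]{HI}, the examples of Bourgain \cite{Bou2} and Bourgain--Guth \cite{BG} are tensored together. When $n$ is even one frequency variable is left over. A Besicovitch set is placed in it, in the manner of \cite{BCSS}.

All the phases are of the form $\inn x\omega+\frac12\inn{\mathbf A(t)\omega}{\omega}$. Ignoring the amplitude, the operator at time $\lambda t$ is the unitary map
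\[
S_tf(x):=\int e^{2\pi i(\inn x\omega+\lambda\inn{\mathbf A(t)\omega}\omega/2)}f(\omega)\,\ud\omega.
\]
Fix a small $c>0$. Each example provides a possibly random $f$, with $|f|\leq1$ and support in $B(0,O(c))$, and sets $Z_t\subset B(0,O(c\lambda))$ such that
\begin{equation}\label{conc}
\mathbb E\int_{Z_t}|S_tf|^2\gtrsim_c1\qquad\text{for $0\leq t\leq c$.}
\end{equation}
The random examples, in $j=1$ or $2$ variables, are built as follows. Let $2^{-m}\sim\lambda^{-1/2}$, let $\omega_\theta$ run over $c2^{-m}\Z^j\cap[0,c)^j$, let $\psi$ be a bump function supported in $B(0,1/2)$, and put
\[
f(\omega):=\sum_\theta\pm\,\psi\big(c^{-1}2^m(\omega-\omega_\theta)\big)e^{-2\pi i\lambda\inn{v_\theta}\omega}
\]
with independent signs. By Plancherel's theorem and Chebyshev's inequality, the image of the $\theta$th term under $S_t$ has half its mass within $O_c(\lambda^{1/2})$ of the \emph{centre} $\lambda(v_\theta-\mathbf A(t)\omega_\theta)$. Thus \eqref{conc} holds for the $O_c(\lambda^{1/2})$-neighbourhood $Z_t$ of the set of centres.

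\subsection{Hyperbolic example}
Take $\mathbf A(t)=\left(\begin{smallmatrix}0&t\\t&t^2\end{smallmatrix}\right)$ and $f(\omega)=\psi(\omega/c)e^{\pi i\lambda\omega_1^2}$. The Fourier transform of $S_tf$ is $g=\psi(\omega/c)e^{\pi i\lambda(\omega_1+t\omega_2)^2}$, which satisfies $\|\partial_1g\|_2\lesssim c\lambda\|g\|_2$ and $\|(\partial_2-t\partial_1)g\|_2\lesssim_c\|g\|_2$. Hence \eqref{conc} holds with $Z_t=\{|x_1|\lesssim c\lambda,\ |x_2-tx_1|\lesssim_c1\}$, and $|Z_t|\lesssim\lambda$.

\subsection{Elliptic example}
Take $\mathbf A(t)=\left(\begin{smallmatrix}t&t^2\\t^2&t+t^3\end{smallmatrix}\right)$ and $v_\theta=(-\omega_{\theta,2},0)$. All the centres lie on the line $x_2=tx_1$, so $|Z_t|\lesssim\lambda^{3/2}$.

\subsection{Besicovitch example}
Take $\mathbf A(t)=t$. Following \cite{Keich}, to the frequency $\omega_\theta=c\sum_{i=1}^m\epsilon_i2^{-i}$, with $\epsilon_i\in\{0,1\}$, assign $v_\theta=c^2\sum_{i=1}^m\epsilon_i2^{-i}i/m$. The centres are $c^2\lambda\sum_i\epsilon_i2^{-i}(i/m-t/c)$. If $(l-1)/m\leq t/c\leq l/m$, then the terms with $i>l$ contribute $O(\lambda2^{-l}/m)$, and so $|Z_t|\lesssim\lambda(1/m+2^{l-m})$. Consequently, $\int_0^c|Z_t|\,\ud t\lesssim\lambda/\log\lambda$.

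\subsection{Tensored examples}
Let $\mathbf A$ be the direct sum of $h$ hyperbolic blocks, $(\sigma-1)/2$ elliptic blocks and one Besicovitch block. For $|t|<1$ the matrix $\mathbf A'(t)$ is invertible with signature $\sigma$, so H1) and H2) hold. Choose $a=1$ near the origin and $c$ correspondingly small. Let $f$ be the tensor product of independent copies of the above functions. Let $Z$ be the set whose slice at time $\lambda t$, for $0\leq t\leq c$, is the product of the sets $Z_t$. By \eqref{conc}, some choice of signs gives $\int_Z|T^\lambda f|^2\gtrsim\lambda$, whilst
\[
|Z|\lesssim\lambda^{h+3(\sigma-1)/4+2}/\log\lambda=\lambda^{(2n+3+\sigma)/4}/\log\lambda.
\]
Since $1/2-1/p=2/(2n+3+\sigma)$, H\"older's inequality yields
\[
\|T^\lambda f\|_p\gtrsim\lambda^{1/2}|Z|^{-(1/2-1/p)}\gtrsim(\log\lambda)^{1/2-1/p}.
\]
This proves Proposition~\ref{nec}.

\section{Proof of Theorems~\ref{main} and~\ref{key}: Preliminaries}\label{prelim}

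\subsection{Reductions}
From now on $n\geq3$. Write $z=(x,t)\in\R^d\times\R$, split vectors in $\R^d$ as $x=(x',x'')\in\R^k\times\R^h$, and let $\mathrm I_\sigma(x',x''):=(x',-x'')$. Let $c_0>0$ be a sufficiently small dimensional constant.

\begin{definition}
A \emph{reduced phase} is a smooth function on $\R^n\times\R^d$ of the form
\[
\varphi(z;\omega)=\inn x\omega+\tfrac t2\inn{\mathrm I_\sigma\omega}\omega+\mathcal E(z;\omega),\qquad
|\partial_z^\alpha\partial_\omega^\beta\mathcal E|\leq C_{\alpha,\beta}\lambda^{1-|\alpha|}\quad(|\alpha|\geq1),
\]
where the $C_{\alpha,\beta}$ are fixed constants, at most $c_0$ when $|\alpha|+|\beta|\leq4$. The associated operator is $Tf(z):=\int e^{i\varphi(z;\omega)}f(\omega)\,\ud\omega$.
\end{definition}

\begin{lemma}\label{reduction}
To prove Theorem~\ref{main} it suffices to show that, for reduced phases, large $\lambda$ and all $\eps>0$,
\begin{equation}\label{goal}
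\int_{B(0,\lambda)}|Tf|^{p_*}\lesssim_\eps\|f\|_2^{2+\gamma_*-\eps}\qquad\text{whenever $|f|\leq\chi_{B(0,1)}$.}
\end{equation}
\end{lemma}

\begin{proof}
Note that $(2+\gamma_*)/2p_*=1/q_*$. Thus, given $q_*<q_1<q$, \eqref{goal} implies $\|Tf\|_{L^{p_*}(B(0,\lambda))}\lesssim\|f\|_\infty|\{f\neq0\}|^{1/q_1}$. If $\|f\|_q=1$, then summing this over the sets $\{|f|\leq1\}$ and $\{|f|\sim2^j\}$, $j\geq0$, gives the $L^q\to L^{p_*}$ bound for $T$. The last assertion of the theorem then follows by interpolation with $L^\infty$.

To pass to a general operator, absorb $2\pi$ into $\phi$ and localise $a$ to a small neighbourhood of a point, which may be taken to be the origin. Subtract functions of $z$ alone and of $\omega$ alone, so that $\phi(z;0)=\phi(0;\omega)=0$. By H1), one may use $x=\partial_\omega\phi(z;0)$ and $t=\pm\inn z{G(0;0)}$ as coordinates. By H2), after a linear change in $\omega$ and the dual change in $x$,
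\[
\phi=\inn x\omega+\tfrac t2\inn{\mathrm I_\sigma\omega}\omega+O\big(|x||\omega|^2+|z|^2|\omega|^2+|z||\omega|^3\big).
\]
Hence $\kappa^{-3}\phi(\kappa^2x,\kappa t;\kappa\omega)$ converges in $C^\infty_{\mathrm{loc}}$ to the sum of the first two terms as $\kappa\to0$. Fix a small $\kappa$ and cut off the error outside a fixed ball. Rescaling produces a reduced phase with parameter $\kappa^3\lambda$. Finally, the amplitude is removed by expanding it as a Fourier series in $\omega$. For bounded $\lambda$ the theorem is trivial.
\end{proof}

\subsection{Basic geometry}
The maps $x\mapsto\partial_\omega\varphi(x,t;\omega)$ and $\xi_z:=\partial_x\varphi(z;\,\cdot\,)$ are diffeomorphisms of $\R^d$, with derivative $\mathrm I+O(c_0)$. For fixed $\omega$, the level sets of $\partial_\omega\varphi(\,\cdot\,;\omega)$ are curves parametrised by $t$. Denote their velocity by $V(z;\omega)\in\R^d$. For $|\omega|\leq200$,
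\begin{equation}\label{vel}
V=-\mathrm I_\sigma\omega+O(c_0),\qquad\partial_\omega V=-\mathrm I_\sigma+O(c_0),\qquad\partial_zV=O(\lambda^{-1}).
\end{equation}
Let $\mathcal G_{z_1,z_2}(\omega):=\partial_\omega\varphi(z_2;\omega)-\partial_\omega\varphi(z_1;\omega)$. Directly from the definition of a reduced phase,
\begin{equation}\label{dich}
\begin{aligned}
|\mathcal G_{z_1,z_2}|&\gtrsim|z_2-z_1|\ \text{ on $B(0,5)$}&&\text{if $|x_2-x_1|>100|t_2-t_1|$,}\\
\partial_\omega\mathcal G_{z_1,z_2}&=(t_2-t_1)(\mathrm I_\sigma+O(c_0))\ \text{ on $\R^d$}&&\text{otherwise.}
\end{aligned}
\end{equation}

\subsection{Local energies}
Henceforth all input functions are in $L^2$ and supported in $B(0,4)$. For $\delta\leq b\leq1$ let $D_b(y',y''):=(by',\delta y'')$, and for integers $N\geq n$ define
\[
E_b^Nf(z):=\int_{\R^d}\Big|\int e^{i(\varphi(z;\omega)+\inn{D_b^{-1}y}{\xi_z(\omega)})}f(\omega)\,\ud\omega\Big|^2\jb y^{-2N}\ud y,\qquad Ef:=E_\delta^nf.
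\]
Up to a constant, $E_b^Nf(z)$ is the square of the $H^{-N}$ norm of the push-forward of $e^{i\varphi(z;\omega)}f(\omega)\,\ud\omega$ under $D_b^{-1}\xi_z$. The following facts are dual to elementary properties of $H^N$.
\begin{itemize}
\item[S1)] Multiplication by $\psi$ has norm $O(\|\psi\|_{C^N})$ on $H^{-N}$.
\item[S2)] Push-forward by a diffeomorphism changes the norm by a bounded factor, if the map and its inverse have bounded derivatives of each positive order.
\item[S3)] $\|u\|_{H^{-N}}^2\sim\sum_j\|\psi_ju\|^2_{H^{-N}}$ for a smooth partition of unity adapted to a boundedly overlapping cover by sets of width $\gtrsim1$.
\end{itemize}

One \emph{convolution inequality} is used repeatedly. Let $A_1,A_2$ be diagonal matrices with entries in $[0,1]$, such that in each coordinate one of the two entries is $1$. Then, for $F\geq0$,
\begin{equation}\label{conv}
\iint F(A_1y_1+A_2y_2)\big(\jb{y_1}\jb{y_2}\big)^{-2N-2d}\,\ud y_1\ud y_2\lesssim\int F(y)\jb y^{-2N}\ud y.
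\end{equation}
Indeed, $\jb{A_1y_1+A_2y_2}\lesssim\jb{y_1}\jb{y_2}$, and the remaining factor is integrable over the $d$ coordinates which parametrise a fibre.

A function of $\omega$ is \emph{smooth at scale $b$} if its derivatives of each order $j\geq0$ are $O(b^{-j})$. For a lattice of cubes $\tau$, the symbol $(\psi_\tau)$ denotes an adapted smooth partition of unity. Given $z_0$, let $U_{z_0}$ be the extension operator with the linearised phase $\varphi(z_0;\omega)+\inn{z-z_0}{\partial_z\varphi(z_0;\omega)}$. This phase is also reduced.

\begin{lemma}\label{energy}
Let $\delta\leq b'\leq b\leq1$.
\begin{enumerate}[a)]
\item If $\psi$ is smooth at scale $b$, then $E^N_b(\psi f)\lesssim E^N_bf$. If the cubes $\tau$ have side $\gtrsim b$, then $E_b^Nf\sim\sum_\tau E_b^N(\psi_\tau f)$.
\item If $|z-z_0|\lesssim R^{1/2}/b$, then replacing $\xi_z$ by $\xi_{z_0}$ changes $E^N_bf(z)$ by a bounded factor.
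\item If $|z-z_0|\lesssim1/b$, then $E_b^Nf(z)\sim E_b^Nf(z_0)$.
\item If $|z-z_0|\lesssim R^{1/2}$, then
\begin{align*}
E_b^Nf(z)&\sim\int|U_{z_0}f(x+D_b^{-1}y,t)|^2\jb y^{-2N}\ud y,\\
|Tf(z)|^2&\lesssim_N\int|U_{z_0}f(x+y,t)|^2\jb y^{-2N}\ud y.
\end{align*}
\item $E_b^Nf\leq(b/b')^kE_{b'}^Nf$. If $Q\ni z_0$ is a cube of side $\sim1/b'$, then $\fint_QE_b^{N+d}f\lesssim E_{b'}^Nf(z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is S1) and S3). In b), $\xi_z\circ\xi_{z_0}^{-1}$ differs from the identity by $O(|z-z_0|/\lambda)=O(\delta/b)$ in every $C^j$. Its conjugate by $D_b$ therefore satisfies the hypothesis of S2). Part c) follows from a) and b), since $e^{i(\varphi(z;\cdot)-\varphi(z_0;\cdot))}$ is smooth at scale $b$ on $B(0,5)$.

In d), the phase and its linearisation differ at $z$ by a function of $\omega$ which is smooth at scale $1$. The first claim thus follows from a) and b). For the second, cut off the exponential of this difference, regard it as a function of $\xi_{z_0}(\omega)$, and use Fourier inversion and Cauchy--Schwarz.

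The first claim in e) is a change of variables. For the second, average d) in $x$ using \eqref{conv}, and then apply c).
\end{proof}

\subsection{Transport}
The letter $\theta$ is reserved for lattice $\delta$-cubes, with centres $\omega_\theta$, and $f_\theta:=\psi_\theta f$. Let $|z-z_0|\lesssim R$. Near $\theta$, the function $\varphi(z;\cdot)-\varphi(z_0;\cdot)$ is affine up to a term which is smooth at scale $\delta$. As $D_\delta$ is scalar, S2) also allows $\xi_z$ to be replaced by the identity. Hence
\begin{equation}\label{transport}
Ef_\theta(z)\sim W_\theta\big(\mathcal G_{z_0,z}(\omega_\theta)\big),
\end{equation}
where
\[
W_\theta(v):=\int\Big|\int e^{i(\varphi(z_0;\omega)+\inn{v+y/\delta}\omega)}f_\theta(\omega)\,\ud\omega\Big|^2\jb y^{-2n}\ud y.
\]
Since $\int W_\theta\sim\|f_\theta\|_2^2$, Lemma~\ref{energy} shows that on any cube $Q$ of side $O(R)$,
\begin{equation}\label{L2}
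\int_Q\big(|Tf|^2+E_b^{n+d}f+Ef\big)\lesssim R\|f\|_2^2.
\end{equation}

\section{Decoupling for local energies}\label{dec sec}

\subsection{Overview}
Let $s:=1+\gamma_0$ and $\Psi(u,v):=u^sv^{1-s}$, with $\Psi(0,0)=0$. Being convex and homogeneous of degree one, $\Psi$ satisfies
\begin{equation}\label{subadd}
\Psi\Big(\sum_ju_j,\sum_jv_j\Big)\leq\sum_j\Psi(u_j,v_j).
\end{equation}
The aim of this section is the following variant of refined decoupling \cite{GIOW,ILX}. Another weighted formulation appears in \cite{CLPY}, and the passage to variable coefficients follows the strategy of \cite{BHS}.

\begin{proposition}\label{dec}
For all $\eps>0$ there is an integer $n_1$ such that, if $N\geq n$, $\delta\leq b_1\leq b\leq1$ and $Q$ is a cube of side at least $b_1^{-2}$, then
\[
\int_Q\Psi\big(E_b^{N+n_1}f,E_{b_1}^Nf\big)\lesssim_{\eps,N}(b/b_1)^\eps\int_{C_\eps Q}E_{b_1}^Nf.
\]
\end{proposition}

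The Bourgain--Demeter theorem \cite{BD,BD2} is used in the following form. Let $q_1$ be a quadratic form on $\R^k$ with Hessian close to the identity. Let $F_l(y',t)=\int e^{i(\inn{y'}\zeta+tq_1(\zeta))}g_l(\zeta)\,\ud\zeta$, where the $g_l$ are supported in bounded dilates of distinct lattice $L^{-1}$-cubes in a fixed ball. If $\Delta$ is a union of lattice $L^2$-cubes forming a box, and $w_\Delta:=(1+L^{-2}\mathrm{dist}(\cdot,\Delta))^{-C'}$ with $C'$ arbitrarily large, then
\begin{equation}\label{BD}
\Big\|\sum_lF_l\Big\|_{L^{2s}(\Delta)}^2\lesssim_{\eps,C'}L^\eps\sum_l\|F_l\|^2_{L^{2s}(w_\Delta)}.
\end{equation}
The inequality extends to Hilbert space-valued $F_l$ by pairing with a Gaussian vector and using Minkowski's inequality.

\subsection{A single step}

\begin{lemma}\label{step}
Let $L\geq1$, $b_1\geq\delta$ and $L^3b_1\leq b\leq L^{-3}$. Suppose $f$ is supported in a ball $B(\omega_0,O(b))$, and let $f_\tau:=\psi_\tau f$ for cubes $\tau$ of side $b/L$. If $N,N'\geq n$ and $Q$ has side at least $b_1^{-2}$, then
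\[
\int_Q\Psi\big(E_b^{N'+d}f,E^N_{b_1}f\big)\lesssim L^\eps\sum_\tau\int_{CQ}\Psi\big(E^{N'}_{b/L}f_\tau,E^N_{b_1}f_\tau\big).
\]
\end{lemma}

\begin{proof}
In the coordinates $(\partial_\omega\varphi(z;\omega_0),t)$, tile $\R^n$ by boxes with $d$ sides of length $L^3/b$ and duration $L^2/b^2$. Their diameter is $O(L^2/b^2)$, which is both $O(b_1^{-2})$ and $O(R^{1/2}/b)$. Fix a box $\Box$ with centre $z_0$, and let $\Box^+$ be a large bounded dilate of it.\medskip

\noindent\textit{Normal form.} Use $\eta:=\xi_{z_0}(\omega)-\xi_{z_0}(\omega_0)$ as the frequency variable, and write
\[
\varphi(z;\omega)-\varphi(z_0;\omega)=c(z)+\inn{y}\eta+S(y,t;\eta),
\]
where $S$ vanishes to second order at $\eta=0$. Here $y=y(z)$ is the image of $\mathcal G_{z_0,z}(\omega_0)$ under a matrix close to the identity, so $(y,t)$ are coordinates. One has $S(0,t_0;\cdot)=0$, $\partial_yS=O(|\eta|^2)$ and $\partial_t^2S=O(|\eta|^2/\lambda)$. Moreover, $\partial_tS(0,t_0;\eta)=q(\eta)+O(|\eta|^3)$ for a quadratic form $q$ with Hessian $\mathrm I_\sigma+O(c_0)$. Thus, on $\Box^+$ and for $|\eta|\lesssim b$,
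\[
S-(t-t_0)q(\eta)=O\big(L^3b+L^4\delta^2b^{-2}+L^2b\big)=O(1),
\]
and for the same reasons this difference is smooth at scale $b$.

Complete the square: $q(\eta)=q_1(\zeta')+q_2(\zeta'')$, where $\zeta=(\eta'+\mathbf B\eta'',\eta'')$, $\mathbf B=O(c_0)$ and $q_1$ is as in \eqref{BD}. Then $\inn y\eta=\inn{y'}{\zeta'}+\inn{y''-\mathbf B^\top y'}{\zeta''}$. The terms involving $\zeta''$ give a multiplier depending on $\zeta''$ alone, which is smooth at scale $\delta$ because $L^3\delta\leq b$. Lemma~\ref{energy} b), S1) and S2) therefore give $E_\beta^{N}g(z)\sim M_\beta^{N}g(y',t)$ on $\Box^+$, for every $N$, $\beta\in\{b,b/L\}$ and $g\in\{f,f_\tau\}$, where
\[
M_\beta^{N}g(y',t):=\int\Big|\int e^{i(\varphi(z_0;\omega)+\inn{y'}{\zeta'}+(t-t_0)q_1(\zeta')+\inn{D_\beta^{-1}j}\zeta)}g(\omega)\,\ud\omega\Big|^2\jb j^{-2N}\ud j.
\]

\noindent\textit{Applying the Bourgain--Demeter theorem.} Rescale $(y',t-t_0)$ by $(b,b^2)$, so that $\Box$ projects into a box $\Delta=\{|y'|_\infty\lesssim L^3,\ |t|\lesssim L^2\}$. Write $f=\sum_lf^l$ using a smooth partition of unity in $\zeta'$ at scale $b/L$. By \eqref{BD}, with values in $L^2(\jb j^{-2N'-2d}\ud j)$,
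\[
\|M_b^{N'+d}f\|_{L^s(\Delta)}\lesssim L^\eps\sum_l\|M_b^{N'+d}f^l\|_{L^s(w_\Delta)}.
\]
The localisation of $f^l$ in $\zeta'$ provides a reproducing kernel at the dual scale. So \eqref{conv}, followed by S1) and S3), gives
\[
M_b^{N'+d}f^l\lesssim M_{b/L}^{N'}f^l\lesssim\sum_\tau M^{N'}_{b/L}f_\tau.
\]
The sum is over those $\tau$ for which $\supp\psi_\tau$ meets the support of the $l$th cutoff, and each $\tau$ occurs for $O(1)$ values of $l$.

By S1), for some $v=v(\tau)=O(1)$ the function $F:=M^{N'}_{b/L}f_\tau$ satisfies
\[
F(y_1',t_1)\lesssim\big(1+L^{-1}|y_1'-y'-(t_1-t)v|+L^{-2}|t_1-t|\big)^CF(y',t).
\]
It follows that $\|F\|_{L^s(w_\Delta)}\lesssim\|F\|_{L^s(2\Delta)}$ if $C'$ is large. Indeed, translation in the direction $(v,1)$ reduces matters to the time interval of $\Delta$. There, at distance $D\gtrsim L^3$ from $\Delta$, one has $F\lesssim D^C\min_\Delta F$ and $w_\Delta\lesssim D^{-C'/3}$. Altogether,
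\begin{equation}\label{local dec}
\Big(\fint_\Box(E_b^{N'+d}f)^s\Big)^{1/s}\lesssim L^\eps\sum_\tau\Big(\fint_{\Box^+}(E_{b/L}^{N'}f_\tau)^s\Big)^{1/s}.
\end{equation}

\noindent\textit{Inserting the weights.} For $z\in\Box^+$ and $\omega\in B(\omega_0,O(b))$, the first $\omega$-derivatives of $\varphi(z;\omega)-\varphi(z_0;\omega)$ are $O(L^3/b)$ and the higher ones are $O(L^2/b^2)$. Its exponential is thus smooth at scale $b_1$. By Lemma~\ref{energy}, each $E_{b_1}^Nf_\tau$ is comparable to a constant $v_\tau$ on $\Box^+$, and $E_{b_1}^Nf\sim\sum_\tau v_\tau$. Now combine \eqref{local dec} with \eqref{subadd} and sum over the boxes meeting $Q$.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{dec})]
Let $J$ be a large integer, $L:=(b/b_1)^{1/J}$ and $n_1:=dJ$. Pass from $b$ to $bL^{-3}$ by the first part of Lemma~\ref{energy} e). Split $f$ into caps of that size, using Lemma~\ref{energy} a) and \eqref{subadd}. Apply Lemma~\ref{step} at the scales $bL^{-j}$ for $3\leq j\leq J-3$, and pass from $L^2b_1$ to $b_1$ by Lemma~\ref{energy} e). Since $\Psi(v,v)=v$, the pieces may be summed by $O(J)$ applications of Lemma~\ref{energy} a). The total loss is $L^{O(1)}(b/b_1)^{\eps/2}$, which is acceptable for large $J$.
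\end{proof}

\section{Incidence estimates for small sets}\label{geom sec}

\subsection{Overview}
Fix an admissible $f$ and a lattice $R$-cube with centre $z_0$. To each pair $\Gamma=(\theta,v)$, with $v\in\R^d$, associate the direction $\omega_\Gamma:=\omega_\theta$ and the curve $\{z:\mathcal G_{z_0,z}(\omega_\theta)=v\}$. Equip the set of pairs with the measure $m:=\sum_\theta W_\theta(v)\,\ud v$. By admissibility,
\begin{equation}\label{frost}
m\{\Gamma:|\omega_\Gamma-\omega|\leq\rho\}\lesssim\rho^d\qquad\text{for all $\omega$ and $\rho\geq\delta$.}
\end{equation}
\emph{In this section the $R$-cube is rescaled to $[0,1]^n$}, so that the $R^{1/2}$-cubes $B$ become $\delta$-cubes. The curves are written $z_\Gamma(t)$, $0\leq t\leq1$. A pair $(\Gamma,t)$ is called an \emph{incidence}, and it \emph{lies in} a set if $z_\Gamma(t)$ does. Incidences are measured by $\iota:=m\times\ud t$, which has total mass $O(1)$.

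Let $\nu(B,S)$ be the measure of the incidences in $B$ with $\omega_\Gamma\in S$, and let $\nu(Y)$ be the measure of all incidences in $Y$. By \eqref{transport}, in the original coordinates,
\begin{equation}\label{dictionary}
\int_BEf_\theta\sim R\,\nu(B,\{\omega_\theta\}).
\end{equation}
By \eqref{dich}, the curves which pass through two given $\rho$-cubes, at times at least $\eta$ apart, have directions in a ball of radius $O(\rho/\eta)$. This will be called the \emph{two-point property}.

\subsection{Bushes}
The first lemma is the bush argument of \cite{Bou1}.

\begin{lemma}\label{bush}
Let $\cF$ be a set of curves, $0<\eta<1$, and $Z$ a union of $J$ cubes of side $\rho\geq\delta$. The incidences in $Z$ with $\Gamma\in\cF$ have measure $O(\eta\,m(\cF)+\eta^{-d-1}J^2\rho^{d+2})$.
\end{lemma}

\begin{proof}
Curves spending time $\ell<\eta$ in $Z$ account for the first term. For any other curve, the pairs of such times which are $\eta/4$-separated have measure at least $\eta\ell/2$. By the two-point property and \eqref{frost}, each pair of cubes accounts for a set of triples $(\Gamma,t_1,t_2)$ of measure $O(\rho^2(\rho/\eta)^d)$.
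\end{proof}

Given a set $Y$ and a dyadic $b$, call an incidence $(\Gamma,t)$ in $Y$ \emph{$(\eta,b)$-dense} if $\Gamma$ lies in $Y$ for a proportion at least $\eta$ of the dyadic $b$-interval containing $t$. The other incidences in $Y$ have measure $O(\eta)$.

\begin{lemma}\label{local bush}
Let $Y$ be $\Lambda$-small, $b\in[\delta,1]$ dyadic, $0<\eta<1$, and $\cI$ a set of incidences in $Y$. For $B\subset Y$, let $\mathrm{Bush}(B)$ be the set of $\delta$-cubes of $Y$ containing a point $z_\Gamma(t_2)$, where $(\Gamma,t_1)\in\cI$ lies in $B$ and $|t_1-t_2|\leq b$. Outside a set of measure $O(\eta)$, every incidence of $\cI$ lies in a cube $B$ with
\[
\#\mathrm{Bush}(B)\gtrsim\eta^{O(1)}\Lambda^{-1}(b/\delta)^{d/2+1}.
\]
\end{lemma}

\begin{proof}
Partition the directions into cubes $\tau$ of side $\delta/b$, and call $(B,\tau)$ heavy if
\[
\nu(B,\tau)>\eta^{-d-2}\delta^{d/2+1}(\delta/b)^{d/2}.
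\]
By \eqref{frost}, the number $J$ of heavy pairs with a given $\tau$ satisfies $J^2\delta^{d+2}\lesssim\eta^{2d+4}(\delta/b)^d$. Applying Lemma~\ref{bush} to each $\tau$ and summing, the heavy pairs carry measure $O(\eta)$. Discard them, together with the incidences which are not $(\eta,b)$-dense. Then discard the cubes in which the remaining measure is less than $\eta\Lambda^{-1}\delta^{d/2+1}$. The total discarded is $O(\eta)$.

Fix a remaining cube $B$. Consider the triples $(\Gamma,t_1,t_2)$ such that $(\Gamma,t_1)$ is a remaining incidence in $B$, $z_\Gamma(t_2)\in Y$ and $\eta b/4\leq|t_1-t_2|\leq b$. They have measure $\gtrsim\eta^2\Lambda^{-1}\delta^{d/2+1}b$. By the two-point property, those with $z_\Gamma(t_2)$ in a given $\delta$-cube involve $O(\eta^{-d})$ cubes $\tau$, and so have measure $O(\eta^{-2d-2}\delta^{d/2+2}(\delta/b)^{d/2})$. Dividing gives the result.
\end{proof}

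In the next two proofs $P$ is a large parameter, and $X\lessapprox X'$ means $X\leq P^CX'$ for a dimensional constant $C$. The first result says that small sets carry little mass if the curves are nearly straight. Define
\[
\mathfrak g(R):=\min\{R^{1/2},\lambda/R\}.
\]

\begin{lemma}\label{gain}
There is $c=c(n)>0$ such that $\nu(Y)\lesssim\Lambda\,\mathfrak g(R)^{-c}$ for every $\Lambda$-small $Y$.
\end{lemma}

\begin{proof}
Let $P:=C(\Lambda+1/\nu(Y))$, and let $b\sim1/\mathfrak g(R)$ be dyadic with $b\geq\delta$. As $\nu(Y)\lesssim1$, it suffices to show $b\gtrapprox1$. By Lemma~\ref{local bush}, half of the incidences in $Y$ lie in $b$-cubes which have $\gtrapprox(b/\delta)^{d/2+1}$ cubes of $Y$ within distance $O(b)$. There are $\lessapprox b^{-d/2-1}$ such $b$-cubes, so the $O(b)$-neighbourhood $Z$ of their union has $|Z|\lessapprox b^{d/2}$.

A set of curves of measure $\gtrapprox1$ spends time $\gtrapprox1$ in these $b$-cubes. By \eqref{vel}, each such curve is within $O(R/\lambda)=O(b)$ of a line with velocity $V(z_0;\omega_\Gamma)$. By \eqref{frost}, the Kakeya maximal function $(\chi_Z)^*_b$ is therefore $\gtrapprox1$ on a set of directions of measure $\gtrapprox1$. Wolff's theorem \cite{Wolff} states that
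\[
\|g_b^*\|_{L^{(n+2)/2}(S^{n-1})}\lesssim_\eps b^{-\frac{n-2}{n+2}-\eps}\|g\|_{L^{(n+2)/2}(\R^n)}.
\]
Hence $1\lessapprox b^{-(n-2)/2-1/4}|Z|\lessapprox b^{1/4}$.
\end{proof}

\subsection{Transverse crossings}
The main geometric result is as follows. Here $z_B$ is the centre of $B$.

\begin{proposition}\label{cross}
Let $Y$ be $\Lambda$-small, $b\in[\delta,1]$ dyadic and $w\geq\max\{b,\delta/b\}$. Let $\ba\in\R^k\times\{0\}$ satisfy $1/2\leq|\ba|\leq2$. For each $B\subset Y$ let
\[
\Pi_B:=\{\omega:|\inn{V(z_B;\omega)}{\mathbf n_B}-\ell_B|\leq w\},
\]
where $\ell_B\in\R$ and $\mathbf n_B$ is a unit vector within $1/100$ of $\ba/|\ba|$. If $\tau$ runs over a boundedly overlapping family of balls of radius $b/100$, then, for some $c=c(n)>0$,
\[
\sum_{B\subset Y}\sum_{\tau\subset\Pi_B}\min\{\nu(B,\tau),\nu(B,\tau-b\ba)\}\lesssim\Lambda w^c.
\]
\end{proposition}

\begin{proof}
For each term of the sum, take the product of the two corresponding restrictions of $\iota$, normalised so that its mass equals that term. Adding these gives a measure $\pi$ on pairs of incidences $(\Gamma,t),(\Gamma',t')$, both of whose marginals are $\lesssim\iota$. On its support, the two incidences lie in a common cube $B$, and
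\begin{equation}\label{pair}
\omega_\Gamma\in\Pi_B,\qquad|\omega_\Gamma-\omega_{\Gamma'}-b\ba|\leq b/50.
\end{equation}
Let $P:=C(\Lambda+1/\|\pi\|)$. Since $\|\pi\|\lesssim1$, it suffices to show $w\gtrapprox1$. In doing so, $w$ may be assumed smaller than any fixed power of $1/P$.\medskip

\noindent\textit{Finding a hypersurface.} Retain only the cubes carrying $\pi$-mass at least half the average. Each has mass $\gtrapprox\delta^{d/2+1}$. The incidences lying in a retained cube $B$ with $\omega_\Gamma\in\Pi_B$ have measure $\gtrapprox1$. By Cauchy--Schwarz, for some $\eta_0\gtrapprox1$, the triples $(\Gamma,t_1,t_2)$ formed by two such incidences with $t_2-t_1\geq\eta_0$ have measure $\gtrapprox1$. A pair of cubes accounts for measure $\lessapprox\delta^{d+2}$, and there are $\lessapprox\delta^{-d/2-1}$ cubes. So some cube $B_1$ is joined in this way to $\gtrapprox\delta^{-d/2-1}$ later retained cubes. Their union $Y_1$ has $\pi$-mass $\gtrapprox1$. Restrict $\pi$ to $Y_1$.

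Let $z_1=(x_1,t_1)$ be the centre of $B_1$, and consider the convex region
\[
\mathcal D:=\{z:\eta_0/2\leq t-t_1\leq2,\ |x-x_1|\leq100(t-t_1)\}.
\]
It contains a neighbourhood of $Y_1$ of width $\gtrapprox1$, and a curve which enters it does not leave. By \eqref{dich}, for $z\in\mathcal D$ there is a unique solution $\omega=\Omega(z)$ of $\mathcal G_{z_1,z}(\omega)=0$. Put
\[
u(z):=(t-t_1)\big(\inn{V(z_1;\Omega(z))}{\mathbf n_{B_1}}-\ell_{B_1}\big).
\]
Implicit differentiation gives $(t-t_1)\partial_x\Omega=-\mathrm I_\sigma+O(c_0)$. If $\Gamma$ joins $B_1$ to the cube containing $z$, then $(t-t_1)|\Omega(z)-\omega_\Gamma|\lesssim\delta$. Hence
\begin{equation}\label{u}
\partial_xu=\mathbf n_{B_1}+O(c_0),\qquad\|u\|_{C^3(\mathcal D)}\lessapprox1,\qquad|u|\lesssim w\ \text{ on $Y_1$.}
\end{equation}
Below, finitely many sets of incidences of measure $O(\eta)$ are discarded. Here $\eta\gtrapprox1$ is chosen so small that, for half of the mass of $\pi$, the first incidence survives.\medskip

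\noindent\textit{The set $Y_1$ consists locally of few sheets.} Discard the incidences in $Y_1$ which are not $\eta$-dense in $Y_1$ at a dyadic scale $\sim w^{1/2}$, and call the remainder $\cI$. For $(\Gamma,t)\in\cI$ there is $t_2$ with $z_\Gamma(t_2)\in Y_1$ and $\eta w^{1/2}\lesssim|t-t_2|\lesssim w^{1/2}$. By \eqref{u} and Taylor's theorem, $|(u\circ z_\Gamma)'(t)|\lessapprox w^{1/2}$.

Apply Lemma~\ref{local bush} to $Y_1$ and $\cI$, and discard the exceptional set. For a surviving incidence in $B$, the set $\mathrm{Bush}(B)$ consists of $\gtrapprox(b/\delta)^{d/2+1}$ cubes within $O(b)$ of $B$. On these cubes,
\[
|u-u(z_B)|\lessapprox\delta+bw^{1/2}+b^2\lesssim bw^{1/2}.
\]
Next consider the $b$-cubes which have more than $\Lambda\eta^{-d-2}(b/\delta)^{d/2+1}$ cubes of $Y$ within distance $O(b)$. There are $O(\eta^{d+2}b^{-d/2-1})$ of them, so by Lemma~\ref{bush} their incidences may be discarded. Any other $b$-cube is the source of at most $\lessapprox1$ pairwise disjoint bushes. Consequently, \emph{in each $b$-cube the values of $u$ at surviving incidences lie in $\lessapprox1$ lattice intervals of length $bw^{1/2}$.}\medskip

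\noindent\textit{Few sheets allow few crossings.} Partition the curves into families $\cF$ according to the lattice $b$-cube containing $(\omega_\Gamma,z_\Gamma(0))$. Let $\cF^*$ be the union of the families whose cubes are within $O(b)$ of that of $\cF$. Curves in $\cF^*$ stay within $O(b)$ of one another, and in \eqref{pair} $\Gamma\in\cF$ implies $\Gamma'\in\cF^*$. For $\Gamma_1,\Gamma_2\in\cF^*$ define
\[
\Delta_{\Gamma_1,\Gamma_2}(t):=b^{-1}\big(u(z_{\Gamma_1}(t))-u(z_{\Gamma_2}(t))\big)
\]
on the interval where both curves are in $\mathcal D$. By \eqref{u}, this function has $C^2$ norm $\lessapprox1$. Say that the curves \emph{cross} at time $t$ if
\[
|\Delta_{\Gamma_1,\Gamma_2}(t)|\leq2w^{1/2}\qquad\text{and}\qquad|\Delta_{\Gamma_1,\Gamma_2}'(t)|\geq1/10.
\]
The interval splits into $\lessapprox1$ pieces on which $\Delta'_{\Gamma_1,\Gamma_2}$ varies by at most $1/20$. So two given curves cross for a set of times of measure $\lessapprox w^{1/2}$.

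For fixed $\cF$ and $t$, sort the $\Gamma\in\cF$ with $(\Gamma,t)$ surviving into classes, according to the lattice interval containing $u(z_\Gamma(t))$. There are $\lessapprox1$ classes. After a final discarding, each class therefore has measure $\gtrapprox m(\cF)$.

Take a pair in the support of $\pi$ whose first incidence $(\Gamma,t)$ survives, with $\Gamma\in\cF$. Since $|z_\Gamma(t)-z_{\Gamma'}(t)|\lesssim\delta$, one has $|\Delta_{\Gamma,\Gamma'}(t)|\lessapprox w$. By \eqref{vel}, \eqref{pair} and \eqref{u},
\[
|\Delta'_{\Gamma,\Gamma'}(t)|\geq|\inn{\mathbf n_{B_1}}{\mathrm I_\sigma\ba}|-1/50-O(c_0)-P^{O(1)}w\geq2/5.
\]
This is where the hypothesis $\mathrm I_\sigma\ba=\ba$ enters. As $|t-t'|\leq\delta$, every $\Gamma_2$ in the class of $\Gamma$ either crosses $\Gamma$ at time $t$ or crosses $\Gamma'$ at time $t'$. So one member of the pair is an incidence $(\Gamma_1,t_1)$, with $\Gamma_1\in\cF^*$, which is crossed by a subset of $\cF$ of measure $\gtrapprox m(\cF)$.

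By Fubini's theorem and Chebyshev's inequality, the incidences with this property have measure $\lessapprox w^{1/2}m(\cF^*)$. Summing in $\cF$, and using the bound on the marginals of $\pi$, gives $1\lessapprox w^{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{key}}\label{key sec}

\subsection{Overview}
The proof is a bootstrap. It suffices to treat small $\eps$. Let $\eps_1>0$ be a small dimensional multiple of $\eps$, let $n_1=n_1(\eps_1)$ be as in Proposition~\ref{dec}, and set $N:=2(n+d+n_1)$.

If $u>Kv$, then $u\leq K^{-\gamma_0}\Psi(u,v)$. By Proposition~\ref{dec} and \eqref{L2}, the left-hand side of \eqref{key eq} is therefore
\begin{equation}\label{lossy}
\lesssim(b/\delta)^{\eps_1}K^{-\gamma_0}R\|f\|_2^2.
\end{equation}
Fix $\varphi$ and $R$. By \eqref{lossy}, there is a least $A\geq1$ such that \eqref{key eq} holds with $C_\eps=A$ for all $f,\Lambda,Y,K$ and $b$. The problem is to show $A\lesssim_\eps1$. In this section implicit constants may depend on $\eps$ and $N$, but the exponents $c$ and $C_1$ depend only on $n$.

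\subsection{Intermediate scales}
For an $R^{1/2}$-cube $B$ write $U_B:=U_{z_B}$. For a function $\sk$ on $\R^d$ let $\sk_b(x):=\det D_b\cdot\sk(D_bx)$. Convolution with $\sk_b$ acts in the $x$ variables.

\begin{lemma}\label{middle}
There is $c=c(n)>0$ such that the following holds if $\eps\leq c$. Suppose $|\sk(y)|\lesssim\jb y^{-2N}$ and $\hat\sk$ is supported in $\{1/2\leq|\xi'|\leq2,\ |\xi''|\leq1\}$. Let $b\in[\delta,1]$ be dyadic and $M:=\min\{b/\delta,1/b\}$. If $f$ is admissible and $Y$ is $\Lambda$-small, then
\[
\sum_{B\subset Y}\int_B\big||U_Bf|^2*\sk_b\big|\lesssim A\Lambda M^{-c}R.
\]
\end{lemma}

\begin{proof}
By \eqref{L2}, $M$ may be assumed large. Let $\kappa$ be a small dyadic dimensional constant, with $c_0\leq\kappa$. Splitting $\sk$ into $O(1)$ pieces, one may suppose that $|(\xi',0)-\ba|\leq\kappa$ on $\supp\hat\sk$, where $\ba$ is as in Proposition~\ref{cross}. Put $L:=M^{1/4}$ and $P:=M^{c_1}$, with $c_1=c_1(n)>0$ small.\medskip

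\noindent\textit{Decomposition.} Let $\tau$ and $\alpha$ denote dyadic cubes of side $\kappa b$ and $\sim L^{-2}$, respectively. Let $f_\alpha$ be $f$ multiplied by a bump function equal to $1$ on $2\alpha$ and supported in $3\alpha$. For fixed $B$, write $|U_Bf|^2*\sk_b=\sum_\alpha F_\alpha$, where
\[
F_\alpha:=\sum_{\tau\subset\alpha}F_\tau,\qquad F_\tau:=\big(U_B(\psi_\tau f)\,\overline{U_Bf}\big)*\sk_b.
\]
Frequencies $\omega$ and $\tilde\omega$ from the two factors contribute only if $\omega-\tilde\omega=b(\ba+O(\kappa))$, so the second factor may be smoothly localised accordingly. Let $\tau^*$ be the ball of radius $b/100$ concentric with $\tau$. By Cauchy--Schwarz, Lemma~\ref{energy} and \eqref{dictionary},
\begin{equation}\label{F bounds}
|F_\alpha|\lesssim E_b^Nf_\alpha\ \text{ on $3B$},\qquad\int_B|F_\tau|\lesssim R\,\beta(B,\tau),
\end{equation}
where $\beta(B,\tau):=\big(\nu(B,\tau^*)\,\nu(B,\tau^*-b\ba)\big)^{1/2}$.

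Let $\nu_\alpha:=R^{-1}\int_BEf_\alpha$, so that $\sum_\alpha\nu_\alpha\lesssim\nu(B)$. Call $\alpha$ \emph{active} for $B$ if
\begin{equation}\label{active}
\nu_\alpha\leq P\sum_{\tau\subset\alpha}\beta(B,\tau).
\end{equation}
By \eqref{F bounds}, the inactive $\alpha$ contribute $O(R/P)$ in total.\medskip

\noindent\textit{Applying the bootstrap hypothesis.} Let $K:=P^{3/\gamma_0}$. From the inequality $\jb y^{-2N}\leq P^2\jb y^{-4N}+P^{-1}\jb y^{-N}$, one obtains $E_b^Nf_\alpha\leq P^2K\,Ef_\alpha+\mathcal R_\alpha$, where
\[
\mathcal R_\alpha:=P^2E_b^{2N}f_\alpha\cdot\chi_{\{E_b^{2N}f_\alpha>KEf_\alpha\}}+P^{-1}E_b^{N/2}f_\alpha.
\]
The set $Y^*:=\bigcup_{B\subset Y}3B$ is a union of $3^n$ sets which are $3^n\Lambda M^d$-small. Each $f_\alpha$ is admissible, and $O(M^{d/2})$ of them are non-zero. By the definition of $A$ and \eqref{L2},
\begin{equation}\label{remainder}
\sum_\alpha\int_{Y^*}\mathcal R_\alpha\lesssim\big(A(\Lambda M^d)^\eps P^{-1}+P^2M^{-d/2}+P^{-1}\big)R.
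\end{equation}

\noindent\textit{Velocity averaging.} The next step is a version of the averaging lemma of \cite{GLPS}. Let $V_\alpha$ be the value of $V(z_B;\cdot)$ at the centre of $\alpha$. The space-time frequencies of $F_\alpha$ are of the form $(\xi,\xi_n)=\partial_z\varphi(z_B;\omega)-\partial_z\varphi(z_B;\tilde\omega)$. Since $(\partial_t+\inn V{\partial_x})\partial_\omega\varphi=0$, they satisfy $\xi=b(\ba+O(\kappa))$ and $\xi_n+\inn{V_\alpha}\xi=O(bL^{-2})$. Thus $F_\alpha=\Phi_\alpha*F_\alpha$ on $\R^n$, where, for standard bump functions $\chi$,
\[
\hat\Phi_\alpha(\xi,\xi_n):=\chi\Big(\frac{\xi/b-\ba}{C\kappa}\Big)\chi\Big(\frac{\xi_n+\inn{V_\alpha}\xi}{b/L}\Big).
\]
Choose $|g|\leq\chi_B$ such that $\int_B|\sum F_\alpha|=\int g\sum F_\alpha$, the sums being over active $\alpha$. This quantity equals $\sum\int g_\alpha F_\alpha$, where $g_\alpha:=\Phi_\alpha(-\,\cdot)*g$ satisfies $|g_\alpha|\lesssim1$.

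The kernel $\Phi_\alpha$ decays rapidly beyond distance $L/b\leq M^{-3/4}R^{1/2}$. Also $\int_{DB}|F_\alpha|\lesssim D^{O(1)}R\nu_\alpha$ for $D\geq1$, by Lemma~\ref{energy} for the linearised phase together with S1). So the complement of $3B$ contributes $O(M^{-1}R\nu(B))$.

On $3B$ use \eqref{F bounds}. The terms $\mathcal R_\alpha$ are controlled by \eqref{remainder}. Since $Ef_\alpha$ is essentially constant on $3B$, what remains is bounded by a multiple of
\begin{equation}\label{main term}
P^2KR\sum_{\alpha\text{ active}}\nu_\alpha\fint_{3B}|g_\alpha|\lesssim P^2KR\,\nu(B)^{1/2}\Big(\sup_{\xi,\xi_n}\sum_{\alpha\text{ active}}\nu_\alpha|\hat\Phi_\alpha(\xi,\xi_n)|^2\Big)^{1/2},
\end{equation}
where Cauchy--Schwarz and Plancherel's theorem have been used.

Take a point attaining the supremum, and set $\mathbf n_B:=\xi/|\xi|$ and $\ell_B:=-\xi_n/|\xi|$. (Cubes for which the supremum vanishes are ignored.) If $\hat\Phi_\alpha$ is non-zero at this point, then $2\alpha\subset\Pi_B$, with $\Pi_B$ as in Proposition~\ref{cross} and $w=C/L$. By \eqref{active}, the supremum is $\lesssim P\sum_{\tau^*\subset\Pi_B}\beta(B,\tau)$. If $c_2$ is the exponent in Proposition~\ref{cross}, then Cauchy--Schwarz gives
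\[
\sum_{B\subset Y}\sum_{\tau^*\subset\Pi_B}\beta(B,\tau)\lesssim(\Lambda L^{-c_2})^{1/2}.
\]
The sum of \eqref{main term} over $B$ is therefore $O(P^3K(\Lambda L^{-c_2})^{1/4}R)$. Choose $c_1$ so small that $P^3K\leq L^{c_2/8}$ and $P^3\leq M$. All the contributions are then acceptable, provided $\eps\leq c_1/2d$.
\end{proof}

\subsection{Closing the bootstrap}
Let $M_0\sim C_2(A\Lambda)^{C_1}$ be dyadic, where $C_1=C_1(n)$ and $C_2$ are large. It will be shown that the left-hand side of \eqref{key eq} is at most
\begin{equation}\label{boot}
CM_0^{3\eps_1}K^{-\gamma_0}R\|f\|_2^2+\Lambda^{-1}R.
\end{equation}
If $3C_1\eps_1\leq\eps\leq1/2$, this yields $A\lesssim A^{1/2}$, which proves the theorem.

For $b\leq M_0^3\delta$, the bound \eqref{boot} follows from \eqref{lossy}. Otherwise, put
\[
b_1:=\min\{b,M_0^{-1}\},\qquad b_2:=M_0\delta<b_1,
\]
\[
e_0:=E_b^{2N}f,\qquad e_1:=E_{b_1}^{N+d}f,\qquad e_2:=E_{b_2}^Nf,\qquad e:=Ef.
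\]

\noindent\textit{The outer scales.} On a cube $Q$ of side $1/b_2\geq M_0^2$, both $e_2$ and $e$ are essentially constant. Proposition~\ref{dec} and Lemma~\ref{energy} e) give $\int_Q\Psi(e_0,e_1)\lesssim M_0^{\eps_1}\int_Qe_2$. (If $b_1=b$, then $e_0\leq e_1$ and the proposition is not needed.) Let $Q_R$ be the $R$-cube containing $Y$. Summing in $Q$, and applying Proposition~\ref{dec} once more,
\begin{align}
\int_{Q_R}\Psi(e_0,e_1)&\lesssim M_0^{\eps_1}R,\label{outer1}\\
\int_{Q_R}\Psi(e_0,e_1)(e_2/e)^{\gamma_0}&\lesssim M_0^{\eps_1}\int_{Q_R}\Psi(e_2,e)\lesssim M_0^{2\eps_1}R\|f\|_2^2.\label{outer2}
\end{align}

\noindent\textit{The intermediate scales.} Let $\mathsf w$ be the convolution of $\jb\cdot^{-2N-2d}$ with a non-zero, non-negative Schwartz function which has Fourier support in the unit ball. Then $\mathsf w\sim\jb\cdot^{-2N-2d}$, and so $e_1\sim|U_Bf|^2*\mathsf w_{b_1}$ on $B$. Let $\chi$ be a bump function on $\R^k$, equal to $1$ on the unit ball and supported in its double. On the Fourier support of $\mathsf w_{b_1}$,
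\[
1=\chi(\xi'/b_2)+\sum_{b_2<\beta\leq b_1}\big(\chi(\xi'/\beta)-\chi(2\xi'/\beta)\big),
\]
with $\beta$ dyadic. Correspondingly, $\mathsf w_{b_1}=\sk^0_{b_2}+\sum_\beta\sk^\beta_\beta$. By \eqref{conv}, the kernels $\sk^0$ and $\sk^\beta$ are $O(\jb y^{-2N})$. The first contributes $O(e_2)$. Lemma~\ref{middle} applies to the others, and the resulting bounds sum geometrically. Hence, on $Y$,
\[
e_1\leq Ce_2+\mathrm{Err},\qquad\text{where}\quad\int_Y\mathrm{Err}\lesssim A\Lambda M_0^{-c}R.
\]

\noindent\textit{Conclusion.} Where $e_1\leq2Ce_2$ and $e_0>Ke$, one has
\[
e_0\lesssim K^{-\gamma_0}\Psi(e_0,e_1)(e_2/e)^{\gamma_0}.
\]
By \eqref{outer2}, this region accounts for the first term of \eqref{boot}. On the set $Y':=Y\cap\{e_1>2Ce_2\}$ one has $e_1\leq2\,\mathrm{Err}$. By H\"older's inequality and \eqref{outer1},
\[
\int_{Y'}e_0\leq\Big(\int_{Q_R}\Psi(e_0,e_1)\Big)^{1/s}\Big(\int_{Y'}e_1\Big)^{1-1/s}\lesssim M_0^{\eps_1}(A\Lambda M_0^{-c})^{1-1/s}R.
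\]
Take $C_1:=4/(c(1-1/s))$, so that $\eps_1\leq c(1-1/s)/2$. The integral is then at most $\Lambda^{-1}R$ once $C_2$ is large. This proves \eqref{boot}.\qed

\section{Proof of Theorem~\ref{main}: from small sets to linear estimates}\label{lin sec}

\subsection{Points of low energy}
Fix $\gamma_1\in(\gamma_*,\gamma_0)$ and $0<\eps<\gamma_*/2$.

\begin{lemma}\label{low}
There is $c=c(\eps)\in(0,1)$ such that the following holds for all $\gamma\in[\gamma_*/2,\gamma_1]$. Let $g$ be admissible with $\|g\|_2\leq\mu\lesssim1$, and let $Q_R$ be a lattice $R$-cube. For $H>0$ and $C_*\geq1$, the set
\[
\cS:=\{z\in Q_R:|Tg(z)|^2>H,\ Eg(z)\leq C_*\mu\delta^{3d/2}\}
\]
satisfies $|\cS|\lesssim_{C_*}H^{-1-\gamma}\mu^{2+\gamma-\eps}R^{1-\gamma/\gamma_*}\mathfrak g(R)^{-c}$.
\end{lemma}

\begin{proof}
Sort the $R^{1/2}$-cubes meeting $\cS$ into sets $Y_i$, $i\geq0$, on which $Eg\sim2^{-i}\mu\delta^{3d/2}$. By \eqref{L2}, $Y_i$ is $O(2^i)$-small. Let $I_i:=\int_{\cS\cap Y_i}|Tg|^2$ and $K:=HR^{1/\gamma_*}/\mu$. Since $1/\gamma_*=3d/4-h/2$, one has $\delta^hH=K\mu\delta^{3d/2}$.

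Let $N$ be given by Theorem~\ref{key} for a small parameter $\eps_2$. Tile $Y_i$ by plates of side $R^{1/2}$ in $x''$ and $1$ in $(x',t)$. By Lemma~\ref{energy} c), d) and \eqref{conv}, the function $E_1^{2N}g$ is essentially constant on each plate. There it dominates both the average of $|Tg|^2$ and the supremum of $\delta^h|Tg|^2$. In particular, $E_1^{2N}g\gtrsim2^iK\,Eg$ on the plates which meet $\cS$. Therefore
\[
I_i\lesssim\int_{Y_i\cap\{E_1^{2N}g\gtrsim2^iKEg\}}E_1^{2N}g.
\]
If $2^iK\geq1$, apply Theorem~\ref{key} with $\Lambda=C2^i(2^iK)^{\gamma_0}\mu^{-2}$. Otherwise use \eqref{L2}. In either case,
\[
I_i\lesssim R\mu^{2-2\eps_2}2^{i\eps_2}(2^iK)^{-\gamma'}\qquad\text{for $0\leq\gamma'\leq(1-\eps_2)\gamma_0$.}
\]
On the other hand, $I_i\lesssim\int_{Y_i}Eg\lesssim R2^i\mathfrak g(R)^{-c(n)}$ by \eqref{dictionary} and Lemma~\ref{gain}. Take the geometric mean of these bounds, with weight $\eps_2$ on the second and $\gamma'=\gamma/(1-\eps_2)$. For small $\eps_2$ the result is summable in $i$, and gives $H|\cS|\lesssim R\mu^{2-\eps}K^{-\gamma}\mathfrak g(R)^{-c}$.
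\end{proof}

\subsection{The two-ends argument}
The next step follows the scheme of \cite{WW,GWX}. It is arranged without pigeonholing, so that the only loss is a small power of the ratio of the scales involved.

\begin{proposition}\label{two ends}
Let $c$ and $\gamma$ be as in Lemma~\ref{low}. Let $|f|\lesssim\chi_{B(0,2)}$ and $\mu:=\|f\|_2$. For all $\eps'>0$, $H>0$, real $1\leq\rho\leq R\leq\lambda$ and balls $B_R$ of radius $R$,
\begin{multline*}
H\,|\{z\in B_R:|Tf(z)|^2>H\}|\\
\lesssim_{\eps,\eps'}(R/\rho)^{\eps'}\rho\mu^2+\mu^{2-\eps}(\mu/H)^\gamma\sup_{\rho\leq S\leq R}(R/S)^{\eps'}S^{1-\gamma/\gamma_*}\mathfrak g(S)^{-c}.
\end{multline*}
\end{proposition}

\begin{proof}
Let $L=L(\eps')$ be a large power of $4$. One may assume that $\rho$ is a large power of $4$, and work with lattice cubes of side $R_j:=\rho L^j$. It is claimed that, if $f$ is admissible at scale $R_j$ and supported in $B(0,2+R_j^{-1/4})$, then $\cS:=\{z\in Q_{R_j}:|Tf|^2>H\}$ satisfies
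\[
|\cS|\leq a_jH^{-1}\|f\|_2^2+a_j'H^{-1-\gamma}\|f\|_2^{2+\gamma-\eps},
\]
where $a_0\lesssim\rho$, $a_0'=0$ and
\[
a_j=C_0a_{j-1},\qquad a_j'=C_0a_{j-1}'+C_LR_j^{1-\gamma/\gamma_*}\mathfrak g(R_j)^{-c}.
\]
Here $C_0$ is independent of $L$. The proposition follows on choosing $L^{\eps'}\geq2C_0$. The case $j=0$ is \eqref{L2}. Let $j\geq1$ and $R:=R_j$, and let $z_0$ be the centre of $Q_R$.\medskip

\noindent\textit{Wave packets.} Expand $e^{i\varphi(z_0;\cdot)}f_\theta$ as a Fourier series on a cube of side $O(\delta)$, and multiply by a bump function $\tilde\psi_\theta$ equal to $1$ on $\supp\psi_\theta$. This gives $f=\sum_\Gamma f_\Gamma$, where $\Gamma=(\theta,v)$, $v$ runs over a lattice of spacing $\sim1/\delta$, and
\[
f_\Gamma=c_\Gamma\tilde\psi_\theta e^{-i(\varphi(z_0;\cdot)+\inn v\cdot)}.
\]
The masses $m_\Gamma:=\delta^d|c_\Gamma|^2$ satisfy $\sum_vm_{\theta,v}\sim\|f_\theta\|_2^2\lesssim\delta^d$. Any partial sum $g=\sum_{\Gamma\in\mathcal W}f_\Gamma$ is a bounded multiple of a function which is admissible at scales $R$ and $R/L$. It is supported in $B(0,2+(R/L)^{-1/4})$. By orthogonality and \eqref{transport},
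\[
\|g\|_2^2\lesssim\sum_{\Gamma\in\mathcal W}m_\Gamma,\qquad Eg\lesssim\delta^d\sum_{\Gamma\in\mathcal W}m_\Gamma w_\Gamma\ \text{ on $Q_R$},
\]
where $w_\Gamma(z):=\jb{\delta(\mathcal G_{z_0,z}(\omega_\theta)-v)}^{-2n}$. In both cases of \eqref{dich},
\begin{equation}\label{two point}
\sum_\Gamma m_\Gamma w_\Gamma(z_1)w_\Gamma(z_2)\lesssim\delta^d\sum_\theta\jb{\delta\,\mathcal G_{z_1,z_2}(\omega_\theta)}^{-2n}\lesssim\delta^d\Big(\frac R{|z_1-z_2|}\Big)^d.
\end{equation}

\noindent\textit{Splitting.} Partition $Q_R$ into cubes $Q$ of side $R/L$, and put $I(\Gamma,Q):=\int_{\cS\cap Q}w_\Gamma$. For each $\Gamma$ select a cube maximising $I(\Gamma,\cdot)$, and write $\Gamma\sim Q$ if $Q$ equals or touches it. Let $f_Q:=\sum_{\Gamma\sim Q}f_\Gamma$ and $g_Q:=f-f_Q$. Then $\sum_Q\|f_Q\|_2^2\lesssim\mu^2$, with a constant independent of $L$.

If $\Gamma\not\sim Q$, then by maximality $I(\Gamma,Q)^2$ is at most the integral of $w_\Gamma(z_1)w_\Gamma(z_2)$ over the pairs in $\cS\times\cS$ with $|z_1-z_2|\geq R/L$. By Cauchy--Schwarz and \eqref{two point},
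\[
\sum_Q\int_{\cS\cap Q}Eg_Q\lesssim\delta^d\sum_\Gamma m_\Gamma\sum_{Q\not\sim\Gamma}I(\Gamma,Q)\lesssim_L\mu\delta^{3d/2}|\cS|.
\]
Hence $Eg_Q(z)\lesssim_L\mu\delta^{3d/2}$ on at least half of $\cS$, where $Q$ is the cube containing $z$. At each such point, either $|Tg_Q|^2>H/4$ or $|Tf_Q|^2>H/4$. Points of the first kind are controlled by Lemma~\ref{low}, applied to each of the $L^n$ functions $g_Q$. Those of the second kind are controlled by the induction hypothesis, which may be summed over $Q$ because $2+\gamma-\eps\geq2$. This proves the claim.
\end{proof}

\subsection{Summing the level sets}
It remains to prove \eqref{goal}. Let $|f|\leq\chi_{B(0,1)}$ and $\mu:=\|f\|_2$. For dyadic $H$ define
\[
\cS_H:=\{z\in B(0,\lambda):|Tf(z)|^2>H\},\qquad r:=(\mu/H)^{\gamma_*}.
\]
If $\cS_H$ is non-empty, then $H\lesssim\mu^2\lesssim\mu$ and so $r\gtrsim1$. Since
\[
\int_{B(0,\lambda)}|Tf|^{p_*}\lesssim\sum_HH^{1+\gamma_*}|\cS_H|=\mu^{\gamma_*}\sum_Hr^{-1}H|\cS_H|,
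\]
it suffices to find $\beta>0$ such that
\begin{equation}\label{level}
H|\cS_H|\lesssim\mu^{2-\eps}\,r\,\big(r^{-\beta}+\min\{r/\lambda,\lambda/r\}^\beta\big).
\end{equation}
For $r\geq\lambda$ this follows from \eqref{L2}. The remaining range is divided at $\lambda^{c_1}$, where $c_1>0$ is a small constant fixed in the first case below.\medskip

\noindent\textit{The range $r\leq\lambda^{c_1}$.} Apply Proposition~\ref{two ends} with $\rho=1$ and $\gamma=\gamma_*(1-c/2)$. For $R\leq\lambda^{2/3}$ and $|g|\lesssim\chi_{B(0,2)}$, it gives
\begin{equation}\label{local}
|\{z\in B_R:|Tg|^2>H\}|\lesssim R^{\eps'}H^{-1-\gamma}\|g\|_2^{2+\gamma-\eps}.
\end{equation}
The first term of the proposition is absorbed because the set is empty unless $H\lesssim\|g\|_2^2$. This estimate is globalised by Tao's method of sparse balls \cite{Tao}.

Let $z_1,\dots,z_J$ be $D$-separated, and put $u_j(y):=\int e^{i(\varphi(z_j;\omega)+\inn y\omega)}f(\omega)\,\ud\omega$. Let $\chi$ be a bump function equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. By \eqref{dich} and stationary phase,
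\[
\int e^{i(\varphi(z_j;\omega)-\varphi(z_l;\omega)+\inn y\omega)}\chi(\omega)^2\,\ud\omega=O(D^{-1})\qquad\text{for $j\neq l$ and $|y|\ll D$.}
\]
A $TT^*$ argument and Schur's test therefore give, for $1\leq S\ll D$,
\begin{equation}\label{orth}
\sum_j|u_j(0)|^2\lesssim\Big(1+\frac JD\Big)\mu^2,\qquad\sum_j\int_{|y|\leq S}|u_j|^2\lesssim\Big(1+\frac{JS^d}D\Big)\mu^2.
\end{equation}

Let $X:=C\mu/H=Cr^{1/\gamma_*}$ with $C$ large. By the first inequality in \eqref{orth}, a maximal $X$-separated set $\mathcal C\subset\cS_H$ has at most $X$ elements. Fix a large integer $\ell$, and set $X_i:=X^{(d+2)^i}$. Assign to each $z\in\mathcal C$ the least $0\leq i<\ell$ for which $\#(\mathcal C\cap B(z,X_{i+1}))\leq X^{(i+1)/\ell}$. Then $\#(\mathcal C\cap B(z,X_i))\geq X^{i/\ell}$.

Among the points with index $i$, choose a maximal $2X_i$-separated subset. Each of its points has at most $X^{1/\ell}$ others within distance $X_{i+1}/2$. The subset thus splits into $O(X^{1/\ell})$ families which are $X_{i+1}/2$-separated. As $i$ varies, the balls of radius $3X_i$ about the points of these families cover $\cS_H$.

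Fix one family $(z_j)$, and let $S:=CX_i$. Define
\[
f_j(\omega):=(2\pi)^{-d}\chi(\omega)e^{-i\varphi(z_j;\omega)}\int e^{-i\inn y\omega}\chi(2y/S)u_j(y)\,\ud y.
\]
The integral is the convolution of $e^{i\varphi(z_j;\cdot)}f$ with a kernel of bounded $L^1$ norm, so $|f_j|\lesssim\chi_{B(0,2)}$. By \eqref{orth}, $\sum_j\|f_j\|_2^2\lesssim\mu^2$. Without the cutoff in $y$, the formula would return $f$. Non-stationary phase in $\omega$ thus gives $|Tf-Tf_j|\lesssim X_i^{-1}\mu$ on $B(z_j,3X_i)$, and this error is less than $H^{1/2}/2$.

Apply \eqref{local} to each $f_j$ at level $H/4$, and sum over all the balls. Provided $3X_\ell\leq\lambda^{2/3}$, it follows that
\[
H|\cS_H|\lesssim\ell X^{1/\ell}X_\ell^{\eps'}\mu^{2-\eps}r^{1-c/2}.
\]
Choose first $\ell$ large and then $\eps'$ small, so that the right-hand side is $O(\mu^{2-\eps}r^{1-c/4})$. Finally, choose $c_1$ so small that the proviso holds for $r\leq\lambda^{c_1}$ and large $\lambda$. This proves \eqref{level} in the present range.\medskip

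\noindent\textit{The range $\lambda^{c_1}\leq r\leq\lambda$.} Choose $0<\beta\leq cc_1/8$ such that $\gamma:=\gamma_*(1+\beta)\leq\gamma_1$. Apply Proposition~\ref{two ends} with
\[
R=\lambda,\qquad\rho=r(r/\lambda)^{c_1/2}\geq\lambda^{c_1/2},\qquad\eps'=\beta.
\]
The first term is $O(\mu^2r(r/\lambda)^{c_1/4})$. For $\rho\leq S\leq\lambda$ one has $\mathfrak g(S)\geq(\lambda/S)^{c_1/4}$, and so the second term is at most
\[
\mu^{2-\eps}\,r\sup_{\rho\leq S\leq\lambda}(r/S)^\beta(\lambda/S)^{\beta-2\beta}=\mu^{2-\eps}\,r\,(r/\lambda)^\beta.
\]
This establishes \eqref{level}, and hence \eqref{goal}. In view of Lemma~\ref{reduction}, the proof of Theorem~\ref{main} is complete.\qed

\end{document}
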